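\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,url}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\D}{\mathrm{d}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}

\title{\bf Independence of Cauchy and Mellin Contours\\ for Functions with Algebraic Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each convergent series expansion of a multivariate algebraic function has its own torus of integration in the Cauchy formula. We prove that these tori are linearly independent in homology. For the reciprocal of a polynomial, this solves a problem posed by Forsberg, Passare, and Tsikh (2000). We then prove independence for the contours of Mellin integrals, and deduce Passare's conjecture in every dimension: the complement of the closed coamoeba of a Laurent polynomial in $d$ variables has at most $d!\Vol(\Delta)$ components, where the Newton polytope $\Delta$ has dimension $d$. In fact, the volume can be replaced by an Euler characteristic. Finally, we prove the conjecture of Henriques (2004) on the convexity of amoeba complements in arbitrary codimension. In each case, holomorphic approximation produces a differential form that detects one contour and ignores the others.
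\end{abstract}

\section{Introduction}

Analytic combinatorics in several variables recovers the coefficients of a generating function by integrating over a torus. Pemantle and Wilson \cite{PW13} developed this approach for rational functions, and Greenwood \cite{Gre18} carried it to bivariate functions $H^{-\beta}$ by deforming the torus on a Riemann surface. Baryshnikov, Jin, and Pemantle \cite{BJP24} treated more general algebraic functions by lifting the torus to an algebraic variety. In all of this work, the integral depends only on the homology class of the torus.

One function usually has many series expansions, converging in different regions, and so it has many tori. A basic question is whether their classes satisfy any linear relations. Forsberg, Passare, and Tsikh raised this question for $1/H$ in \cite{FPT00}. It appears on Baryshnikov's list of problems in analytic combinatorics \cite{Bar}, and it was among the problems taken up at the 2022 AIM workshop on the subject \cite{AIM22}.

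We show that there are no relations, for any algebraic function in any number of variables. The proof rests on one observation: if a compact set is preserved by a holomorphic flow, then so is its holomorphic hull. This forces the hull of a union of tori to stay away from the walls that separate them. The same observation applies to the noncompact contours of Mellin integrals, where it proves a conjecture of Passare. A related approximation argument proves a conjecture of Henriques. To our knowledge, all three problems were previously settled only in the special cases described in Section \ref{history}.

The results are stated in Section \ref{results} and proved in Sections \ref{setup} through \ref{codim}. Section \ref{examples} contains examples, including a generating function from \cite{Gre18}.

\section{Historical Background}\label{history}

Throughout, $\T=(\C^*)^d$, and $\Log:\T\to\R^d$ and $\Arg:\T\to(\R/2\pi\Z)^d$ record the logarithms of the moduli and the arguments of the coordinates. We write $\D z/z$ for $\D z_1/z_1\wedge\cdots\wedge\D z_d/z_d$. Let $H=\sum a_\alpha z^\alpha$ be a nonzero Laurent polynomial with complex coefficients and Newton polytope $\Delta$. Its zero set in $\T$ is $\V$, and $\M=\T\setminus\V$. The ring of regular functions on $\M$ is $\C[\M]=\C[z_1^{\pm1},\ldots,z_d^{\pm1},1/H]$.

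\subsection{Cauchy Tori and Amoebas}

The \emph{amoeba} of $H$ is $\A=\Log\V$. The components $E$ of $\R^d\setminus\A$ are convex, and they correspond to the Laurent expansions of $1/H$. The coefficients of the expansion on $E$ are integrals over the torus $T_E=\Log^{-1}(x)$, for any $x\in E$. Forsberg, Passare, and Tsikh \cite{FPT00} showed that the \emph{order} $\nu(E)$, defined by
\begin{equation}\label{order}
\nu_k(E)=\frac{1}{(2\pi i)^d}\int_{T_E}\frac{z_k\,\partial_kH}{H}\,\frac{\D z}{z},
\end{equation}
is an injective map from the components to $\Delta\cap\Z^d$.

Their problem asks whether the classes $[T_E]$ are independent in $H_d(\M)$. They proved this for products of linear factors whose amoeba complement has the maximal number of components. Lushin and Pochekutov \cite{LP19} proved it for Harnack curves. The difficulty is that the orders distinguish the classes only linearly, while there can be many more than $d+1$ components.

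\subsection{Mellin Contours and Coamoebas}

The \emph{coamoeba} of $H$ is $\Arg\V$. Let $\Omega$ be the complement of its closure in $(\R/2\pi\Z)^d$. Each $\theta\in\Omega$ gives a contour $\Gamma_\theta=\Arg^{-1}(\theta)$ in $\M$. Nilsson and Passare \cite{NP13} and Berkesch, Forsg\aa rd, and Passare \cite{BFP14} studied the integrals of $z^sH^{-\beta}\,\D z/z$ over these contours. They are $A$-hypergeometric functions of the coefficients of $H$, and their linear independence was known in special cases.

Passare conjectured that $\Omega$ has at most $d!\Vol(\Delta)$ components. Forsg\aa rd and Johansson \cite{FJ14} proved this for $d=2$. The general bound is also asserted in an earlier preprint of Nisse \cite{Nis09}, but \cite{FJ14} treats it as a conjecture, and we do not use that preprint.

\subsection{Higher Codimension}

If a variety in $\T$ has codimension $k>1$, the components of its amoeba complement no longer carry the relevant information. Answering a question of Sturmfels, Henriques \cite{Hen04} proposed a homological form of convexity: a $(k-1)$-cycle in an affine $k$-plane should bound in the complement only if it does so within that plane. He proved this for cycles whose winding numbers all have the same sign, and conjectured it in general. Bushueva and Tsikh \cite{BT12} proved the conjecture for complete intersections. See \cite{NS16} for further discussion and for tropical analogues.

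\section{Main Results}\label{results}

Let $F$ be an algebraic function of $z_1,\ldots,z_d$. Its \emph{Riemann domain} $X$ consists of all holomorphic germs obtained by continuing $F$ along paths in $\T$. The projection $\pi:X\to\T$ is a local biholomorphism with finite fibers. Since $X$ is a domain of existence, it is a Stein manifold, by the theorems of Cartan--Thullen and Oka.

A \emph{Cauchy torus} is a compact connected component of $\pi^{-1}(\Log^{-1}(x))$ for some $x\in\R^d$. It is a finite cover of $\Log^{-1}(x)$. Near it, $F$ has a convergent expansion $\sum a_rz^r$, with $r\in\frac1q\Z^d$ for some integer $q$. This expansion is unique up to the \emph{conjugations} $a_r\mapsto e^{2\pi i\,r\cdot n}a_r$, where $n\in\Z^d$. Conversely, every such expansion of a branch of $F$ comes from a Cauchy torus.

\begin{theorem}\label{algebraic}
Let $T_1,\ldots,T_m$ be Cauchy tori of an algebraic function, carrying pairwise nonconjugate expansions. Then their classes are linearly independent in $H_d(X;\C)$.
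\end{theorem}

For $F=1/H$, we have $X=\M$, and this is the statement asked for in \cite{FPT00}. In this case we prove more.

\begin{theorem}\label{tori}
Let $H$ be any nonzero Laurent polynomial, and let $U=\Log^{-1}(\R^d\setminus\A)$.
\begin{enumerate}
\item[(a)] Every holomorphic function on $U$ is a limit of elements of $\C[\M]$, uniformly on compact sets.
\item[(b)] For every local system $\mathcal L$ of abelian groups on $\M$, the map $\bigoplus_EH_d(T_E;\mathcal L)\to H_d(\M;\mathcal L)$ is injective.
\item[(c)] The classes $[T_E]$ form part of a basis of $H_d(\M;\Z)$. In particular, the number of components of $\R^d\setminus\A$ is at most the Betti number $b_d(\M)$.
\end{enumerate}
\end{theorem}

The Morse-theoretic approach to asymptotics writes a torus as an integer combination of cycles attached to critical points \cite{PW13,BMP22}. Whenever those cycles form a basis, part (c) says that the multiplicity vectors of the different expansions are independent, even modulo every prime.

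There is also a consequence for the series themselves. For real $\beta$, a branch of $H^{-\beta}$ over $E$ has an expansion with exponents in $-\beta\nu(E)+\Z^d$. Let $b(\sigma)$ be the Bernstein--Sato polynomial of $H$ on $\T$. Thus $b(\sigma)H^\sigma=P(\sigma)H^{\sigma+1}$ for a differential operator $P(\sigma)$ whose coefficients are polynomials in $\sigma$ and $z_k^{\pm1}$.

\begin{corollary}\label{series}
Suppose that $b(-\beta-j)\neq0$ for all integers $j\geq1$. Then the expansions of $H^{-\beta}$, one for each component $E$, are linearly independent as formal series.
\end{corollary}

The hypothesis holds for all $\beta>0$ if $H$ is squarefree and $\V$ has only normal crossings, since then $-1$ is the only possible root of $b$. It holds for every $H$ if $d\geq2$ and $\beta\geq d-1$, since the roots of $b$ lie in $(-d,0)$ by \cite{Sai94}.

We turn to Mellin contours. Assume that $\Delta$ has dimension $d$, and define the open cone
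\[
\mathcal C=\{(s,\beta)\in\R^d\times\R_{>0}: s/\beta\text{ lies in the interior of }\Delta\}.
\]
For $\theta\in\Omega$, fix a lift of $\theta$ to $\R^d$ and a continuous branch of $\log H$ on $\Gamma_\theta$. Put
\begin{equation}\label{mellin}
I_\theta(f;s,\beta)=\int_{\R^d}f(e^{x+i\theta})\,e^{s\cdot(x+i\theta)}\,H(e^{x+i\theta})^{-\beta}\,\D x.
\end{equation}
We will see that this converges when $(s,\beta)\in\mathcal C$ and $f$ is bounded on $\Gamma_\theta$.

\begin{theorem}\label{coamoeba}
Suppose that $\Delta$ has dimension $d$, and let $\theta_1,\ldots,\theta_m$ lie in distinct components of $\Omega$.
\begin{enumerate}
\item[(a)] For each $(s,\beta)\in\mathcal C$, there are $f_1,\ldots,f_m\in\C[\M]$, bounded on every $\Gamma_{\theta_j}$, such that $\det\big(I_{\theta_j}(f_i;s,\beta)\big)\neq0$.
\item[(b)] We have $m\leq|\chi(\M)|\leq d!\Vol(\Delta)$, where $\chi$ is the Euler characteristic.
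\end{enumerate}
\end{theorem}

Part (b) contains Passare's conjecture. When $\V$ is smooth, $|\chi(\M)|=|\chi(\V)|$ is the number of critical points of $z^r$ on $\V$ for generic $r$ \cite{Huh13}. So the number of Mellin contours is bounded by the number of solutions of the usual critical point equations.

\begin{corollary}\label{hypergeometric}
In the setting of Theorem \ref{coamoeba}, let $A\subset\Delta\cap\Z^d$ contain the support of $H$, and suppose that the differences of elements of $A$ generate $\Z^d$. For each $(s,\beta)\in\mathcal C$, the integrals $I_{\theta_j}(1;s,\beta)$ are linearly independent as germs of functions of the coefficients $(a_\alpha)_{\alpha\in A}$.
\end{corollary}

Our last result is the conjecture of Henriques.

\begin{theorem}\label{henriques}
Let $V\subset\T$ be a closed analytic subset of pure codimension $k\geq1$, and let $\A_V=\Log V$. For every affine $k$-plane $\Pi\subset\R^d$, the map
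\[
\widetilde H_{k-1}(\Pi\setminus\A_V;\Z)\longrightarrow\widetilde H_{k-1}(\R^d\setminus\A_V;\Z)
\]
is injective.
\end{theorem}

\section{Proof Set-Up}\label{setup}

A holomorphic form of top degree is automatically closed. To show that contours are independent, it is therefore enough to find a holomorphic function that is large on one contour and small on the others. We proceed as follows.
\begin{enumerate}
\item In this section, we show that flows preserve holomorphic hulls, and we record a way to concentrate a polynomial near one point of a hull.
\item In Section \ref{cauchy}, we apply the first fact to rotations. The hull of a union of Cauchy tori is again a union of Cauchy tori, so locally constant functions can be approximated.
\item In Section \ref{mellinproof}, we apply it to dilations. The Mellin contours meet at infinity, so we separate them with Gaussians instead of locally constant functions.
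\item In Section \ref{codim}, we approximate a winding number by a holomorphic function. This turns an integral with mixed signs into a positive one.
\end{enumerate}

\subsection{Holomorphic Hulls}

Let $X$ be a Stein manifold, and let $\Hol(X)$ be its ring of holomorphic functions. The \emph{hull} of a compact set $K\subset X$ is the compact set
\[
\widehat K=\{p\in X:|f(p)|\leq\sup\nolimits_K|f|\text{ for all }f\in\Hol(X)\}.
\]
We use two standard facts from \cite[Chapter 5]{Hor90}.
\begin{itemize}
\item (Oka--Weil.) A function holomorphic near $\widehat K$ is a uniform limit on $\widehat K$ of elements of $\Hol(X)$. If $X$ is an affine algebraic variety, regular functions suffice.
\item If $U$ is an open neighborhood of $\widehat K$, then $X$ has a smooth strictly plurisubharmonic exhaustion function that is negative on $K$ and positive outside $U$.
\end{itemize}

\subsection{Flows Preserve Hulls}

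The next lemma is in the spirit of the continuity principle of Docquier and Grauert \cite{DG60}, but it has a direct proof.

\begin{lemma}\label{flow}
Let $\xi$ be a holomorphic vector field on a Stein manifold $X$, with local flow $\phi_t$. Let $K$ be compact. Suppose that for all real $t$, the map $\phi_t$ is defined on $K$ and $\phi_t(K)=K$. Then the same is true of $\widehat K$.
\end{lemma}

\begin{proof}
Since $\widehat K$ is compact, there is $\epsilon>0$ such that $\phi_t$ is defined near $\widehat K$ for all complex $|t|\leq2\epsilon$. Let $f\in\Hol(X)$. By Cauchy's estimates in $t$, the series
\[
f\circ\phi_t=\sum_{n\geq0}\frac{t^n}{n!}\,\xi^nf
\]
converges uniformly on $\widehat K$ for $|t|\leq\epsilon$. Each partial sum belongs to $\Hol(X)$, so it has the same maximum modulus on $\widehat K$ as on $K$. For real $|t|\leq\epsilon$, it follows that
\[
\sup_{\widehat K}|f\circ\phi_t|=\sup_K|f\circ\phi_t|=\sup_K|f|.
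\]
The number $\epsilon$ does not depend on $f$. Hence $\phi_t(\widehat K)\subset\widehat K$ for all real $|t|\leq\epsilon$. Iterating in both directions gives the result.
\end{proof}

\subsection{Concentrating Near a Point}

The following is a quantitative form of Rossi's local maximum principle \cite{Ros60}, proved by the $\bar\partial$ method of H\"ormander and Wermer \cite{HW68}.

\begin{lemma}\label{peak}
Let $L\subset\C^N$ be compact with $\widehat L=L$, and let $B$ be an open ball centered at $p\in L$. Suppose that $q$ is holomorphic near $\overline B$, that $q(p)=0$, and that $\re q>0$ on $(L\cap\overline B)\setminus\{p\}$. Then there are polynomials $F_n$ and a constant $c>0$ such that, uniformly on $L$,
\[
F_n=\mathbf 1_B\,e^{-nq}+O(e^{-cn}).
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\psi$ with compact support in $B$ that equals $1$ near $p$. For some $c>0$, we have $\re q>c$ on the compact set $L\cap\overline B\cap\overline{\{\psi\neq1\}}$. The set $L$ has a basis of bounded pseudoconvex neighborhoods. Choose one, $W$, on whose intersection with the support of $\bar\partial\psi$ we still have $\re q>c$.

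The form $\bar\partial(\psi e^{-nq})=e^{-nq}\bar\partial\psi$ is then $O(e^{-cn})$ on $W$. By H\"ormander's theorem \cite[Chapter 4]{Hor90}, it equals $\bar\partial u_n$ for a function with $\|u_n\|_{L^2(W)}=O(e^{-cn})$. The interior estimate
\[
\sup_L|u_n|\leq C\big(\|u_n\|_{L^2(W)}+\sup_W|\bar\partial u_n|\big)
\]
shows that $u_n=O(e^{-cn})$ on $L$. The function $\psi e^{-nq}-u_n$ is holomorphic on $W$, so it can be approximated within $e^{-cn}$ on $L$ by a polynomial $F_n$. Finally, $(\psi-\mathbf 1_B)e^{-nq}=O(e^{-cn})$ on $L$.
\end{proof}

\section{Independence of Cauchy Tori}\label{cauchy}

Let $X$ be the Riemann domain of an algebraic function, and let $U\subset X$ be the union of all its Cauchy tori. The vector fields $z_k\partial_k$ lift to commuting holomorphic vector fields on $X$. Moving a Cauchy torus along their real flows for a short time gives other Cauchy tori, and these fill a neighborhood of it. Thus $U$ is open. The expansion of $F$ is the same on all of these nearby tori, so its conjugacy class is constant on each component of $U$.

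\begin{lemma}\label{hull}
If $K\subset X$ is a compact union of Cauchy tori, then $\widehat K\subset U$.
\end{lemma}

\begin{proof}
The real flows of the fields $iz_k\partial_k$ preserve $K$. By Lemma \ref{flow}, they define an action of $\R^d$ on $\widehat K$, which covers the action on $\T$ by rotations.

Let $p\in\widehat K$. The subgroup $2\pi\Z^d$ permutes the finite set $\widehat K\cap\pi^{-1}(\pi(p))$, so the stabilizer of $p$ has finite index in $2\pi\Z^d$. The orbit of $p$ is therefore compact. It is also connected and open in $\pi^{-1}(\Log^{-1}(x))$, where $x=\Log\pi(p)$. So it is a Cauchy torus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{algebraic}]
Let $K=T_1\cup\cdots\cup T_m$. The tori lie in distinct components $U_1,\ldots,U_m$ of $U$. By Lemma \ref{hull}, the indicator function of $U_i$ is holomorphic near $\widehat K$. Approximate it on $\widehat K$ by $f_i\in\Hol(X)$. The forms $f_i\,\pi^*(\D z/z)$ are closed, and their periods over the $T_j$ can be made arbitrarily close to
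\[
\delta_{ij}\,(2\pi i)^d\deg(\pi|_{T_j}).
\]
So the period matrix can be made invertible, and the classes are independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tori}]
Take $F=1/H$, so that $X=\M$ and $U=\Log^{-1}(\R^d\setminus\A)$. Every compact subset of $U$ lies in a compact union of Cauchy tori. Part (a) now follows from Lemma \ref{hull} and the Oka--Weil theorem.

For (b), let $K$ be the union of the tori $T_E$. By Lemma \ref{hull}, there is a strictly plurisubharmonic exhaustion $\varphi$ of $\M$ such that $N=\{\varphi\leq0\}$ satisfies $K\subset N\subset U$. After a small perturbation, $\varphi$ is a Morse function and $0$ is a regular value. Its critical points have index at most $d$ \cite{AF59}. Up to homotopy, $\M$ is therefore obtained from $N$ by attaching cells of dimension at most $d$. Hence $H_{d+1}(\M,N;\mathcal L)=0$, and $H_d(N;\mathcal L)\to H_d(\M;\mathcal L)$ is injective.

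Since each $E$ is convex, the inclusion $K\to U$ is a homotopy equivalence. It factors through $N$, so $H_d(K;\mathcal L)\to H_d(N;\mathcal L)$ is also injective. This proves (b).

The group $H_d(\M;\Z)$ is finitely generated and free, because $\M$ is a smooth affine variety of dimension $d$. By (b) with $\mathcal L=\Z/p$, the classes $[T_E]$ remain independent modulo every prime $p$. They therefore extend to a basis.
\end{proof}

The original question of \cite{FPT00} also has an elementary answer, which shows the mechanism clearly. Suppose that $\sum c_E[T_E]=0$. Given $f_1,\ldots,f_n\in\C[\M]$, rotate each of them separately, and set
\[
\Phi(\varphi_1,\ldots,\varphi_n)=\sum_Ec_E\int_{T_E}\prod_{j=1}^nf_j(e^{i\varphi_j}z)\,\frac{\D z}{z},\qquad\varphi_j\in\R^d.
\]
This function is real analytic. Each derivative at the origin is a period of a regular form over $\sum c_ET_E$, so it vanishes. Hence $\Phi$ is identically zero. Now average over all the $\varphi_j$, choosing each $f_j$ among the functions $z_k\partial_kH/H$. By Equation \eqref{order}, we get $\sum c_EQ(\nu(E))=0$ for every polynomial $Q$. The orders are distinct, so every $c_E$ is zero.

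For the next proof and for Section \ref{mellinproof}, define operators on $\C[\M]$ by
\begin{equation}\label{nabla}
\nabla_kg=z_k\partial_kg+s_kg-\beta\,\frac{z_k\partial_kH}{H}\,g.
\end{equation}
They satisfy $z_k\partial_k(gz^sH^{-\beta})=(\nabla_kg)z^sH^{-\beta}$.

\begin{proof}[Proof of Corollary \ref{series}]
Series supported on different cosets of $\Z^d$ cannot cancel. So it is enough to consider a relation, with coefficients $c_E$, among expansions supported on one coset $-s+\Z^d$. For each $E$ involved, the chosen branch $h_E$ of $z^sH^{-\beta}$ is single valued and nonzero on $\Log^{-1}(E)$. The relation says that
\[
\lambda(f)=\sum_Ec_E\int_{T_E}fh_E\,\frac{\D z}{z}
\]
vanishes on all Laurent polynomials $f$.

Let $J$ be the space of $f\in\C[\M]$ such that $\lambda(gf)=0$ for all Laurent polynomials $g$. It contains $1$ and is closed under multiplication by Laurent polynomials. Since $\lambda\circ\nabla_k=0$ and $\nabla_k(gf)=g\nabla_kf+(z_k\partial_kg)f$, it is also closed under each $\nabla_k$. Hence $JH^{-\beta}$ is closed under all differential operators with Laurent polynomial coefficients. The Bernstein--Sato identity at $\sigma=-\beta-j$ now gives $H^{-j}\in J$ for all $j\geq1$, by induction. Thus $\lambda$ vanishes on $\C[\M]$.

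By Theorem \ref{tori}(a), we can approximate the function that equals $1/h_E$ on $\Log^{-1}(E)$ and zero on the rest of $U$. This gives $c_E=0$.
\end{proof}

\section{Independence of Mellin Contours}\label{mellinproof}

In this section, $\Delta$ has dimension $d$. Let $\mu(z)$ be the maximum of $|z^\alpha|$ over $\alpha\in\Delta\cap\Z^d$. This maximum is always attained at a vertex of $\Delta$.

\subsection{Bounds Along the Contours}

The following facts are known (see \cite{NP13}), and we include the short proofs.

\begin{lemma}\label{bounds}
\begin{enumerate}
\item[(a)] A point $\theta$ lies in $\Omega$ if and only if $|H|/\mu$ is bounded below by a positive constant on $\Gamma_\theta$.
\item[(b)] Every component of the preimage of $\Omega$ in $\R^d$ is bounded, and maps homeomorphically onto a component of $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|H(e^{i\varphi}z)-H(z)|\leq C|\varphi|\mu(z)$ for $\varphi\in\R^d$. So a lower bound on $\Gamma_\theta$ persists for nearby arguments, and it implies $\theta\in\Omega$.

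Conversely, suppose that $H(z_n)/\mu(z_n)\to0$ with $z_n=e^{x_n+i\theta}$. Along a subsequence, the Laurent polynomials $H(e^{x_n}z)/\mu(z_n)$ converge. The limit has a nonzero coefficient at some vertex, and it vanishes at $z=e^{i\theta}$. By Hurwitz's theorem, the polynomials in the subsequence have zeros tending to $e^{i\theta}$. So $\theta$ lies in the closure of the coamoeba. This proves (a).

For (b), consider an edge of $\Delta$ with primitive direction $v$. The terms of $H$ on this edge sum to $z^\gamma h(z^v)$, where the polynomial $h$ has a root $\eta\neq0$. If $v\cdot\theta\equiv\arg\eta\pmod{2\pi}$, choose $z\in\Gamma_\theta$ with $z^v=\eta$. Choose $w\in\R^d$ whose maximum on $\Delta$ is attained exactly on the edge. Then $H(e^{tw}z)/\mu(e^{tw}z)\to0$ as $t\to\infty$, so $\theta\notin\Omega$.

Each edge thus gives a periodic family of parallel hyperplanes that misses the preimage of $\Omega$. The edge directions span $\R^d$, so the components of the preimage are bounded. Each component covers a component of $\Omega$, and no nonzero translation preserves a bounded set. So the covering has one sheet.
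\end{proof}

By (a), for $\theta\in\Omega$ and $(s,\beta)\in\mathcal C$, the function $z^sH^{-\beta}$ decays exponentially in $x$ along $\Gamma_\theta$. Hence the integral in Equation \eqref{mellin} converges for bounded $f$. The functions $z_k\partial_kH/H$ are bounded on $\Gamma_\theta$, so $|\log H|\leq C(1+|x|)$ there. It follows that the integral is real analytic in $(s,\beta)\in\mathcal C$.

\subsection{Making the Contours Bounded}

Suppose first that there is a set $A$ as in Corollary \ref{hypergeometric}. Define
\[
\iota:\M\to\C^A,\qquad u_\alpha=z^\alpha/H(z).
\]
The image satisfies $\sum a_\alpha u_\alpha=1$, together with all homogeneous binomial relations among the monomials $z^\alpha$. Let $Y\subset\C^A$ be the variety defined by these equations.

Because the differences of elements of $A$ generate $\Z^d$, each $z_k$ is a Laurent monomial of degree zero in the $u_\alpha$. For the same reason, a solution of the binomial equations with nonzero coordinates has the form $u_\alpha=tz^\alpha$. The linear equation then forces $t=1/H(z)$. So $\iota$ identifies $\M$ with $Y\cap(\C^*)^A$.

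Under this identification, $z_k\partial_k$ is the restriction of the polynomial vector field $\xi_k$ on $\C^A$ given by
\begin{equation}\label{field}
\xi_ku_\alpha=u_\alpha\Big(\alpha_k-\sum_{\gamma\in A}\gamma_ka_\gamma u_\gamma\Big).
\end{equation}

Let $K$ be the closure of $\iota(\Gamma_{\theta_1}\cup\cdots\cup\Gamma_{\theta_m})$ in $\C^A$. It is compact by Lemma \ref{bounds}(a), and the real flows of the $\xi_k$ preserve it. Since $\Arg z$ is a continuous function of $u\in(\C^*)^A$, the points of $K$ with nonzero coordinates are exactly the points of the $\iota(\Gamma_{\theta_j})$. The hull $\widehat K$ lies in $Y$.

\begin{lemma}\label{rays}
There is a compact set $S\subset\Omega$ such that $\widehat K\cap(\C^*)^A=\iota(\Arg^{-1}S)$.
\end{lemma}

\begin{proof}
Suppose that $\iota(z)\in\widehat K$. By Lemma \ref{flow}, the real flows starting at $\iota(z)$ exist for all time and stay in $\widehat K$. By Equation \eqref{field}, no coordinate $u_\alpha$ can become zero along them. So they stay in $\iota(\M)$, where they multiply the coordinates of $z$ by positive numbers. Therefore the whole contour through $z$ lies in $\M$ and maps into $\widehat K$. This defines the set $S$.

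Since $\widehat K$ is bounded, $|H|/\mu$ has a uniform positive lower bound on $\Arg^{-1}S$. Thus $S\subset\Omega$, by Lemma \ref{bounds}(a). If $\theta$ is a limit point of $S$, the same bound gives $H(e^{i\theta})\neq0$. Then $\iota(e^{i\theta})\in\widehat K$ by continuity, so $S$ is closed.
\end{proof}

\subsection{Separating the Contours}

\begin{lemma}\label{gaussian}
Fix $j$ and $(s,\beta)\in\mathcal C$. There are polynomials $F_n$ on $\C^A$ such that $n^{d/2}I_{\theta_i}(F_n\circ\iota;s,\beta)$ tends to a nonzero limit if $i=j$, and tends to zero if $i\neq j$.
\end{lemma}

\begin{proof}
Use Lemma \ref{bounds}(b) to identify the component of $\Omega$ containing $\theta_j$ with a bounded open subset of $\R^d$. Let $S_j$ be the part of $S$ in this component. It is compact and contains $\theta_j$. Choose a point $\theta'\in S_j$ farthest from $\theta_j$, and put
\[
v=\theta'-\theta_j,\qquad p=\iota(e^{i\theta'}).
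\]

Near $p$, the vector $\zeta=\log z-i\theta'$ is a holomorphic function of $u\in\C^A$, with $\zeta(p)=0$. It is injective on $Y$ near $p$. Write $\zeta=x+iy$. By Lemma \ref{rays}, the points of $\widehat K$ near $p$ satisfy $\theta'+y\in S_j$. For these points $|v+y|\leq|v|$, which means that $|y|^2\leq-2v\cdot y$. Define
\[
q=\sum_{k=1}^d\zeta_k^2+4i\,v\cdot\zeta.
\]
On $\widehat K$ near $p$, we then have
\[
\re q=|x|^2-|y|^2-4v\cdot y\geq|x|^2+|y|^2.
\]
So Lemma \ref{peak} applies to $L=\widehat K$ and any sufficiently small ball $B$ about $p$. Let $F_n$ be the resulting polynomials.

If $v\neq0$, then $p\notin K$, and we may take $B$ disjoint from $K$. In that case $F_n\to0$ uniformly on $K$, while $F_n(p)\to1$. This contradicts $p\in\widehat K$. Hence $v=0$.

Now take $B$ so small that it meets $\iota(\Gamma_{\theta_i})$ only for $i=j$. On $\Gamma_{\theta_j}$, we have $F_n\circ\iota=e^{-n|x|^2}+O(e^{-cn})$ in a neighborhood of $x=0$. On the rest of that contour, and on all the other contours, $F_n\circ\iota=O(e^{-cn})$. The weight $z^sH^{-\beta}$ is continuous and integrable on each contour. Therefore the limit is zero for $i\neq j$, and for $i=j$ it is
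\[
\pi^{d/2}\,e^{is\cdot\theta_j}H(e^{i\theta_j})^{-\beta}\neq0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{coamoeba}(a) and Corollary \ref{hypergeometric}]
By Lemma \ref{gaussian}, the functionals $I_{\theta_j}(\,\cdot\,;s,\beta)$ are linearly independent on the polynomials in the functions $z^\alpha/H$, $\alpha\in A$. These functions are bounded on the contours. This proves Theorem \ref{coamoeba}(a) when $A$ exists.

In general, replace $H$ by $H^n$ and $\beta$ by $\beta/n$. This changes neither $\M$, nor $\Omega$, nor the integrals. For large $n$, we may take $A=n\Delta\cap\Z^d$.

For the corollary, note that the bound in Lemma \ref{bounds}(a) survives small changes in the coefficients $a_\alpha$. We may therefore differentiate under the integral sign:
\[
\partial_{a_{\alpha_1}}\cdots\partial_{a_{\alpha_n}}I_\theta(1;s,\beta)=(-1)^n\beta(\beta+1)\cdots(\beta+n-1)\,I_\theta\Big(\prod_{l=1}^n\frac{z^{\alpha_l}}{H};s,\beta\Big).
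\]
A relation among the germs would thus be a relation among the functionals.
\end{proof}

\subsection{Counting the Contours}

We use three published results, each valid for an arbitrary Laurent polynomial $H$.
\begin{itemize}
\item Treat $s$ and $\beta$ as indeterminates in Equation \eqref{nabla}. The quotient of $\C(s,\beta)\otimes\C[\M]$ by the sum of the images of $\nabla_1,\ldots,\nabla_d$ has dimension $|\chi(\M)|$ over $\C(s,\beta)$. This follows from work of Loeser and Sabbah \cite{LS91}; see \cite{BBKP19} and \cite[Theorem 1.1]{AFST24}.
\item For generic $(s,\beta)$, the function $z^sH^{-\beta}$ has exactly $|\chi(\M)|$ critical points on $\M$, all nondegenerate \cite{Huh13}.
\item A system of $d$ Laurent polynomials supported in $\Delta$ has at most $d!\Vol(\Delta)$ isolated zeros in $\T$ \cite{Ber75}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{coamoeba}(b)]
The critical point equations $s_kH-\beta z_k\partial_kH=0$ are supported in $\Delta$. So the last two results give $|\chi(\M)|\leq d!\Vol(\Delta)$.

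Suppose that $m>|\chi(\M)|$. Choose $f_1,\ldots,f_m$ as in part (a), at one point $(s_0,\beta_0)\in\mathcal C$. The determinant
\[
D(s,\beta)=\det\big(I_{\theta_j}(f_i;s,\beta)\big)
\]
is real analytic on the connected set $\mathcal C$ and is not identically zero. By the first result, after clearing denominators, there is an identity
\begin{equation}\label{relation}
\sum_{i=1}^mc_i(s,\beta)f_i=\sum_{k=1}^d\nabla_kg_k.
\end{equation}
Here the $c_i\in\C[s,\beta]$ are not all zero, and $g_k\in\C[\M][s,\beta]$.

The $g_k$ involve only finitely many functions $z^\gamma/H^l$. For each of them, $(s+\gamma,\beta+l)\in\mathcal C$ when $(s,\beta)$ is near $t(s_0,\beta_0)$ and $t$ is large. So on a nonempty open subset of $\mathcal C$, every $g_kz^sH^{-\beta}$ decays exponentially along every $\Gamma_{\theta_j}$, as do its first derivatives. On this subset,
\[
I_{\theta_j}(\nabla_kg_k;s,\beta)=\int_{\R^d}\frac{\partial}{\partial x_k}\big(g_kz^sH^{-\beta}\big)\,\D x=0.
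\]
Equation \eqref{relation} then shows that $D$ vanishes at every point of this subset where some $c_i$ is nonzero. These points form a nonempty open set, so $D$ is identically zero. This is a contradiction.
\end{proof}

\section{Convexity in Higher Codimension}\label{codim}

We now prove Theorem \ref{henriques}. As in \cite{Hen04}, the proof uses the positivity of integration over a complex variety. The additional step is a holomorphic factor that corrects the signs of the winding numbers.

Let $m=d-k$ be the dimension of $V$. We may assume that $m\geq1$ and that $\Pi\not\subset\A_V$. The set $\A_V$ is closed, because $\Log$ is proper. Choose orthonormal affine coordinates $(y,\ell)\in\R^k\times\R^m$ in which $\Pi=\{\ell=0\}$. We also regard $y$ and $\ell$ as functions on $\T$, through $\Log$. Each $\ell_j$ is locally the real part of an affine function $L_j$ of $\log z$. The form
\[
\D L=\D L_1\wedge\cdots\wedge\D L_m
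\]
is single valued and holomorphic on $\T$.

Let $\sigma$ be a smooth reduced $(k-1)$-cycle in $\Pi\setminus\A_V$. Write $\sigma=\partial\tau$ for a $k$-chain $\tau$ in $\Pi$. The multiplicity $c(y)$ of $\tau$ is the winding number of $\sigma$ about $y$. It is integer valued, compactly supported, and locally constant off the support of $\sigma$. By Alexander duality, $\sigma$ bounds in $\Pi\setminus\A_V$ if and only if $c$ vanishes on $\Pi\cap\A_V$ \cite[Theorem VI.7.8]{Bre93}.

\begin{lemma}\label{rank}
Suppose that $c$ does not vanish identically on $\Pi\cap\A_V$. Then there is a point $p\in V$ with $\ell(p)=0$ and $c(y(p))\neq0$, such that every neighborhood of $p$ contains smooth points of $V$ where $\D L|_V\neq0$.
\end{lemma}

\begin{proof}
The set $K_0=\{z\in V:\ell=0,\ c(y)\neq0\}$ is nonempty and compact. Let $p$ maximize $\sum|z_j|^2$ on $K_0$. Near $p$, the fiber $\{z\in V:L(z)=L(p)\}$ lies in $K_0$. If it had positive dimension at $p$, it would contain a nonconstant analytic disc centered at $p$. This contradicts the maximum principle for $\sum|z_j|^2$.

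So $p$ is isolated in its fiber, and $L|_V$ is a finite map near $p$. Since $V$ has pure dimension $m$, this map has rank $m$ on a dense set of nearby smooth points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{henriques}]
Suppose that $\sigma=\partial\tau'$ for a smooth chain $\tau'$ in $\R^d\setminus\A_V$. We must show that $c=0$ on $\Pi\cap\A_V$. The cycle $\tau-\tau'$ bounds a chain $\kappa$ in $\R^d$. Choose $\epsilon>0$ so that the supports of $\sigma$ and $\tau'$ are more than $3\epsilon$ away from $\A_V$.

We first replace the chains by forms. Let $\rho_1(y)$ and $\rho_2(\ell)$ be smooth nonnegative functions of integral one, supported in the $\epsilon$-balls about the origin, with $\rho_2(0)>0$. Regard $\tau$, $\tau'$, and $\kappa$ as currents, and convolve them with $\rho_1\rho_2$. The result for $\tau'$ vanishes near $\A_V$. The result for $\tau$ is, up to sign,
\[
(c*\rho_1)(y)\,\rho_2(\ell)\,\D\ell_1\wedge\cdots\wedge\D\ell_m.
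\]
Near any point of $\A_V$ with $|\ell|\leq\epsilon$, the function $c*\rho_1$ equals $c$ and is locally constant. So the result for $\kappa$ gives a smooth compactly supported $(m-1)$-form $\psi$ on $\R^d$ such that, near $\A_V$,
\begin{equation}\label{exact}
\D\psi=c(y)\,\rho_2(\ell)\,\D\ell_1\wedge\cdots\wedge\D\ell_m.
\end{equation}

Let $f$ be any Laurent polynomial. The form $\D(f\,\D L)$ has type $(m+1,0)$, so it vanishes on $V$. The form $\Log^*\psi$ has compact support, and integration over $V$ is a closed current \cite{Lel57}. Therefore
\[
\int_V\Log^*(\D\psi)\wedge f\,\D L=0.
\]
Substitute Equation \eqref{exact}, and use $\D\ell_j=\frac12(\D L_j+\D\overline L_j)$. Every term containing more than $m$ holomorphic differentials vanishes on $V$. We obtain
\begin{equation}\label{orthogonal}
\int_Vf\,c(y)\,\D\omega=0,\qquad\text{where }\D\omega=\rho_2(\ell)\,i^{m^2}\D L\wedge\D\overline L.
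\end{equation}
The measure $\omega$ on $V$ is nonnegative.

It remains to choose $f$. Let $Q\subset\R^d$ be the product of a closed ball containing the support of $c$ with the ball $|\ell|\leq\epsilon$. Since $Q$ is compact and convex, every point outside $\Log^{-1}(Q)$ is separated from it by a Laurent monomial. Since $V$ is the common zero set of a family of holomorphic functions on $\T$, the compact set $K=V\cap\Log^{-1}(Q)$ satisfies $\widehat K=K$.

The function $c(y)$ is locally constant, and hence holomorphic, near $K$. By the Oka--Weil theorem, there is a Laurent polynomial $f$ with $|f-c|<\frac12$ on $K$. Because $c$ is integer valued, $\re(fc)\geq\frac12c^2$ on $K$. The integrand in Equation \eqref{orthogonal} is supported in $K$, so
\[
\int_Vc(y)^2\,\D\omega=0.
\]
By Lemma \ref{rank}, this is possible only if $c$ vanishes on $\Pi\cap\A_V$.
\end{proof}

\section{Examples}\label{examples}

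\subsection{A Product of Binomials}

Let $H=(1-x)(1-y)(1-xy)$. Its zero set consists of three copies of $\C^*$ through one point, so $\chi(\V)=-2$ and $\chi(\M)=2$. The coamoeba consists of three circles, which cut the real torus into two triangles. The Euler characteristic bound in Theorem \ref{coamoeba} is therefore attained, while the volume bound is $6$.

The amoeba consists of three lines through the origin, so its complement has six components. We have $b_1(\M)=5$, and hence $b_2(\M)=6$. By Theorem \ref{tori}(c), the six tori form a basis of $H_2(\M;\Z)$.

\subsection{The Graph Coloring Polynomial}

The graph coloring example in \cite{Gre18} leads to the coefficients of $H^{-1/2}$, where
\[
H=1-2x(1+y)-x^2(1-y)^2.
\]
In the torus coordinates $X=x$ and $Y=xy$, this becomes $1-2(X+Y)-(X-Y)^2$. The curve is a smooth parabola. It meets each axis twice and the line at infinity once, so $\V$ is a sphere with five punctures. Thus $\chi(\M)=3$, which matches the three critical points found in \cite{Gre18}. By Theorem \ref{coamoeba}, $\Omega$ has at most three components, whereas the volume bound is four.

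Since $\V$ is irreducible, $b_1(\M)=3$ and $b_2(\M)=5$. The three vertices of the Newton triangle give three components of the amoeba complement. The roots of $1-2X-X^2$ have different moduli, so there is another component with $|X|=1$ and $|Y|$ small, and a symmetric one with the variables exchanged. By Theorem \ref{tori}(c), there are no others, and the five tori form a basis of $H_2(\M;\Z)$. By Corollary \ref{series}, the five expansions of $H^{-1/2}$ are linearly independent.

\subsection{Two Limitations}

Independence of the tori does not imply independence of the expansions of every function. The four Laurent expansions of $1/(1-x)+1/(1-y)$ have alternating sum zero.

Also, Theorem \ref{tori} has no direct analogue in higher codimension. Let $V\subset(\C^*)^3$ be the union of the disjoint curves $\{(t,1,1)\}$ and $\{(1,t,-1)\}$. Its amoeba is a pair of crossing lines, so $H_1(\R^3\setminus\A_V)$ has rank three. By duality, $H_4(\T\setminus V)\cong H^1_c(V)$ has rank two. So taking preimages under $\Log$ is not injective on homology.

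\section{Future Research}

We do not know whether the condition on the Bernstein--Sato polynomial can be removed from Corollary \ref{series} when $\beta>0$. In particular, we have not shown that the Laurent expansions of $1/H$ are always independent in three or more variables. A counterexample would need a singular zero set.

The bounds in Theorems \ref{tori} and \ref{coamoeba} are both attained in some cases, and it would be useful to characterize equality. When equality holds for amoebas, every cycle in $\M$ of dimension $d$ is homologous to an integer combination of Cauchy tori. This includes the cycles attached to individual critical points. Their contributions to asymptotics could then be expressed exactly in terms of series coefficients.

Finally, Lemma \ref{flow} applies to any holomorphic flow. It should give similar results for contours that are circles in some variables and rays in the others, and for Mellin integrals of general algebraic functions.

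\end{document}
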